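# Quasilinear wave equations are well-posed down to scaling in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all sufficiently high space dimensions $n$, general quasilinear wave systems are locally well-posed in $H^s\times H^{s-1}$ for every $s>n/2$. This range is optimal. They are also globally well-posed for data that are small in the scale-invariant norm of $\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$. No null condition or symmetry is assumed.

## 1. Introduction

On $\mathbb R^{1+n}$ consider
$$g^{\alpha\beta}(u)\,\partial_\alpha\partial_\beta u=q^{\alpha\beta}(u)(\partial_\alpha u,\partial_\beta u).\tag{1.1}$$
Here $u$ has finitely many real components, and the $q^{\alpha\beta}$ are bilinear maps depending smoothly on $u$. The metric $g$ is smooth and Lorentzian with spacelike time slices, normalized by $g^{00}=-1$. Write
$$u[t]=(u,\partial_tu)(t),\qquad \mathcal H^s=H^s\times H^{s-1},\qquad \mathcal B^s=\dot B^s_{2,1}\times\dot B^{s-1}_{2,1}.$$
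The scaling exponent is $s=n/2$.

### Previous results

Local well-posedness of (1.1) in $\mathcal H^s$ is known in the following ranges.

| Range | Dimensions | Source |
|---|---|---|
| $s>n/2+1$ | all | Hughes–Kato–Marsden [HKM] |
| $s>n/2+3/4$ | $n\ge3$ | Bahouri–Chemin [BC], Tataru [T1] |
| $s>n/2+2/3$ | $n\ge3$ | Tataru [T2] |
| $s>n/2+1/2$ | $n=3,4,5$ | Smith–Tataru [ST] |

For $n=3$ see also [KR, W2]. In that dimension the last line is sharp by Lindblad [L]. For $n\ge6$ the best published general result I know is [T2]; see the account in [CW]. Tataru [T3] expected the Smith–Tataru threshold to hold in all higher dimensions, and posed the open problem of improving it for $n\ge4$.

Better results have required special structure.

* For the Einstein equations with $n=3$, the exponent $s=2$ is reached in [KRS].
* For timelike minimal surfaces, Ai–Ifrim–Tataru [AIT] come within $1/4$ of a derivative of scaling. A further gain for $n=3$ is in [MR].
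* For radial solutions, C. Wang [CW] obtains $s>n/2$.
* For constant $g$, Tataru [T4] obtains $s>n/2$ when $n\ge5$, and Sterbenz [St] reaches the critical Besov space when $n\ge6$.

### New results

There is an absolute constant $n_0$, independent of the system and of the number of unknowns, for which the following theorems hold. Put $\mathcal X=\mathcal B^{n/2}\cap\mathcal B^{n/2-1}$.

**Theorem 1.** Let $n\ge n_0$. There is $\epsilon>0$ such that every $H^\infty$ datum with $\|u[0]\|_{\mathcal B^{n/2}}<\epsilon$ has a global smooth solution. The solution map extends uniquely to a continuous map
$$\{u[0]\in\mathcal X:\|u[0]\|_{\mathcal B^{n/2}}<\epsilon\}\to C_b(\mathbb R;\mathcal X).$$
Its values solve (1.1), and uniformly in $t$,
$$\|u[t]\|_{\mathcal B^{n/2}}\lesssim\|u[0]\|_{\mathcal B^{n/2}},\qquad \|(u-\tilde u)[t]\|_{\mathcal B^{n/2-1}}\lesssim\|(u-\tilde u)[0]\|_{\mathcal B^{n/2-1}}.$$
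For $n/2<s<n/2+2$ one also has $\|u[t]\|_{\dot{\mathcal H}^s}\lesssim\|u[0]\|_{\dot{\mathcal H}^s}$, and continuous dependence in $\mathcal X\cap\dot{\mathcal H}^s$.

**Theorem 2.** Let $n\ge n_0$ and $s>n/2$. For every ball in $\mathcal H^s$ there is $t_*>0$ such that $H^\infty$ data in the ball have smooth solutions on $[-t_*,t_*]$. The solution map extends uniquely to a continuous map from the ball to $C([-t_*,t_*];\mathcal H^s)$, whose values solve (1.1). For $s\le n/2$ this is false in general.

Thus Tataru's problem is solved, with the optimal exponent, for $n\ge n_0$. Theorem 1 applies in particular to the reduced vacuum Einstein equations in wave coordinates near Minkowski space.

The constant $n_0$ is effective but large, and nothing is claimed for $4\le n<n_0$. As in [AIT], rough solutions are unique as limits of smooth solutions.

### Method and credits

A related approach is Q. Wang's treatment of rough Einstein metrics [W1], which builds on [K, KR]. Her idea is that a metric which solves an equation is regular enough to support a Morawetz estimate of the lowest order. Together with Bernstein's inequality, that one estimate replaces both a parametrix and higher-order energies. A term that cannot be estimated, in her case the time derivative of the shift, is removed by modifying the energy current.

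Our argument resembles this scheme, but works at a regularity where no component of $\partial g$ is controlled in $L^1L^\infty$. Two differences stand out.

1. All of $\partial g$ is removed from the current, one frequency at a time, using the equation for the metric (§5). Unlike [W1], this uses a paradifferential decomposition.
2. The Morawetz weight is centred on a second wave instead of on a light cone (§7). Nearly parallel waves are absorbed by Bernstein's inequality.

Borrowed ideas include:

* normal forms [Sh] and balanced modified energies [AIT];
* frequency envelopes and iterated renormalization [Tao];
* Beals' commutator classes [B];
* interaction Morawetz estimates [CKSTT], as adapted to quasilinear flows in [IT, IPT].

We use without proof the classical theory of (1.1) for $H^\infty$ data. This comprises local existence, finite speed of propagation, smooth dependence on parameters, and continuation while $u$ and $\partial u$ stay bounded. We also use one theorem of Nazarov and Peller, stated as (2.1).

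## 2. A calculus with dimension-independent losses

**Conventions.** The frequencies $\lambda,\mu,\nu,\theta$ are dyadic, $\bar\nu=\max(\nu,1)$, and $D=-i\nabla$. The real radial Littlewood–Paley multiplier $P_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$, and $f_\lambda=P_\lambda f$. Unlabelled norms are $L^2_x$ norms or operator norms. We write $X^{\rm h}=(X+X^*)/2$.

Implicit constants may depend on $n$ and on the system. **Exponents denoted by $C$ are absolute:** they depend on neither. We take $n$ large compared with all such exponents.

A *weight of order $r$ at scale $\nu$* is a positive function satisfying
$$w(x)\lesssim\langle\nu(x-y)\rangle^rw(y),\qquad|\partial^\alpha w|\lesssim\nu^{|\alpha|}w.$$
All orders will be absolute integers. We write $f=O_\nu(w)$ if $|\partial_x^\alpha f|\lesssim_\alpha\nu^{|\alpha|}w$ for all $\alpha$.

Operators act on $L^2(\mathbb R^n;\mathcal K)$, where $\mathcal K$ is a finite-dimensional Hilbert space. Constants do not depend on $\dim\mathcal K$. An operator is *scalar* if it has the form $B\otimes\mathrm{Id}_{\mathcal K}$.

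Let $\nu\le\Lambda$ and $h=\nu/\Lambda$. Let $\mathrm{ad}^\alpha$ denote products of the commuting derivations $\Lambda[x_j,\cdot]$ and $\nu^{-1}[D_j,\cdot]$. Put $\|M\|_l=\sum_{|\alpha|\le l}\|\mathrm{ad}^\alpha M\|$. For a weight $w$ at scale $\nu$, write
$$M\in S_{\nu,\Lambda}(w)\quad\text{if}\quad\|w^{-1}\mathrm{ad}^\alpha M\|\lesssim1\ \text{ for }|\alpha|\le k.$$
The class grows when $\nu$ increases or $\Lambda$ decreases.

Here $k$ is a large absolute integer. Each use of the next two lemmas may lower $k$ by an absolute amount. They are applied in chains of bounded length, except in Step 2 of §5, where no derivative is lost. We therefore fix the initial $k$ first and $n_0$ afterwards.

**Lemma 2.1.** Write $S=S_{\nu,\Lambda}$.

(a) If $w(x)\lesssim\langle\Lambda(x-y)\rangle^rw(y)$, then
$$\|wMw^{-1}\|\lesssim\sum_{|\alpha|\le r+1}\|\mathrm{ad}_{\Lambda x}^\alpha M\|.$$
Consequently $S(w)^*=S(w)$ and $S(w)S(w')\subset S(ww')$. Also $\|w'Mf\|\lesssim\|ww'f\|$ for $M\in S(w)$ and any weight $w'$ at scale $\Lambda$.

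(b) If $f$ is a scalar function with $\nabla f=O_\nu(\nu w)$, then $[f,S(w')]\subset hS(ww')$.

(c) If $B$ is scalar, then $\|[B,M]\|\lesssim h\|B\|_2\|M\|_1$. Consequently $[S(w),S(w')]\subset hS(ww')$ when one factor is scalar.

*Proof.* (a) Rescale to $\Lambda=1$. A dyadic partition of unity in $x-y$ gives $M=\sum_{R\ge1}M_R$, with the kernel of $M_R$ supported in $|x-y|\lesssim R$. Multiplying a kernel by $\psi(x-y)$ costs a factor $\lesssim\|\hat\psi\|_{L^1}$ in operator norm. Factoring monomials of degree $l$ out of the cutoffs therefore gives
$$\|M_R\|\lesssim R^{-l}\sum_{|\alpha|\le l}\|\mathrm{ad}^\alpha_xM\|.$$
Tile space by cubes of side $R$. The operator $M_R$ connects each cube to boundedly many others, on which $w$ varies by a factor $\lesssim R^r$. Take $l=r+1$ and sum over $R$. For the consequences, apply this to $w^{-1}\mathrm{ad}^\alpha M$.

(b) On the same cubes, $f$ differs from a constant by $O(hR^{r+1}w)$. Sum as before and use the Leibniz rule.

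(c) Nazarov and Peller [NP] prove that functions in $\dot B^1_{\infty,1}$ are operator Lipschitz on commuting self-adjoint tuples. In particular, for two such tuples with bounded differences,
$$\|b(X)-b(X')\|\lesssim\big(\|b\|_\infty\|\nabla^2b\|_\infty\big)^{1/2}\max_j\|X_j-X_j'\|.\tag{2.1}$$
Take $X'=e^{isN}Xe^{-isN}$ with $N$ self-adjoint, and let $s\to0$. This bounds $\|[b(X),N]\|$ by the same constant times $\max_j\|[X_j,N]\|$. The bound extends to all $N$ by taking real and imaginary parts.

By a dilation assume $\nu=h^{1/2}$ and $\Lambda=h^{-1/2}$. Let $\phi_0$ be the normalized standard Gaussian, let $\phi_z$ be its phase-space translates, and put $b(z)=\langle B\phi_z,\phi_z\rangle$. Then $\|b\|_\infty\le\|B\|_2$ and $\|\nabla^2b\|_\infty\lesssim h\|B\|_2$.

On $L^2(\mathbb R^n_x\times\mathbb R^n_y)$ the tuple $X=(x+y,D_x-D_y)$ commutes. Put $\iota f=f\otimes\phi_0$ and $B'=\iota^*b(X)\iota$. Testing on exponentials shows that the Weyl symbol of $B'$ is $b$ convolved with a Gaussian. The function $b$ is itself the Weyl symbol of $B$ convolved with a Gaussian. So $B'$ is a centred Gaussian average of phase-space translates of $B$, and Taylor's formula gives $\|B-B'\|\lesssim h\|B\|_2$.

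Moreover $[B',M]=\iota^*[b(X),M\otimes1]\iota$, and $\|[X_j,M\otimes1]\|\le h^{1/2}\|M\|_1$. The commutator form of (2.1) gives the inequality. The weighted version follows from (a), (b) and
$$[wB,w'M]=ww'[B,M]+w[B,w']M+w'[w,M]B.\qquad\square$$

For a symbol $m(p,\eta,\xi)$ with values in bilinear maps, put
$$m(p;f,g)(x)=(2\pi)^{-2n}\iint e^{ix\cdot(\xi+\eta)}m(p(x),\eta,\xi)[\hat f(\eta),\hat g(\xi)]\,d\eta\,d\xi.$$
Linear symbols $m(p,D)$ are also quantized with $p(x)$ on the left.

The parameter $p$ will stay in a small ball. After a cutoff in $p$, every symbol has a rapidly convergent Fourier series in $p$. In estimates we may therefore assume that $m=e(p)m_0$, with $e$ scalar and $m_0$ independent of $p$. We call this *separating $p$*.

**Lemma 2.2.** Let $m_0(\eta,\xi)$ be supported in $|\eta|\lesssim\nu$, and suppose
$$\sup_\xi\nu^{-n/2}\|(\nu\partial_\eta)^\alpha(\Lambda\partial_\xi)^\beta m_0\|_{L^2_\eta}\lesssim1,\qquad|\alpha|+|\beta|\le k.\tag{2.2}$$
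Let $f_x(y)$ satisfy, for all $\alpha$,
$$\nu^{n/2}\|\langle\nu(x-y)\rangle^{-C}(\nu^{-1}\partial_x)^\alpha f_x(y)\|_{L^2_y}\lesssim w(x).$$
Then the operator $g\mapsto m_0(f_x,g)(x)$ belongs to $S_{\nu,\Lambda}(w)$.

*Proof.* Rescale to $\nu=1$, and let $\check m_0$ be the inverse Fourier transform in $\eta$. The operator is $\int \check m_0(y,D)[f_x(x-y),g](x)\,dy$, where $D$ acts on $g$ only. By Cauchy–Schwarz this is pointwise
$$\lesssim w(x)\,\|\langle y\rangle^C\check m_0(y,D)g(x)\|_{L^2_y}.$$
Plancherel in $x$ and $y$ gives the $L^2$ bound. Commuting with $x$ differentiates $m_0$ in $\xi$. Commuting with $D$ multiplies $m_0$ by $\eta$ or differentiates $f_x$ in $x$. $\square$

## 3. The a priori estimate

To cover (1.1) together with its linearization, consider real solutions of
$$\partial_tV=\mathcal N(V):=\sum\sigma_0(D)\big[F(u)\big(\sigma_1(D)V,\dots,\sigma_J(D)V\big)\big].\tag{3.1}$$
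The sum is finite, $J\ge1$, and each $F$ is smooth with values in multilinear maps. We assume the following.

* The $\sigma_i$ are smooth off the origin and homogeneous. For $i\ge1$ their degrees are positive integers with sum $r\le3$. The degree of $\sigma_0$ is $1-r$.
* The function $u$ consists of some components of $V$, and $\partial_tu=\sigma(D)V$ with $\sigma$ of degree one.
* The terms with $J=1$ have total symbol $\sum\sigma_0(\xi)F(p)\sigma_1(\xi)=-i\mathcal A(p,\xi)$, where
$$\mathcal A=a^+\pi^++a^-\pi^-,\qquad a^\pm=\mathbf b(p)\cdot\xi\pm|\xi|_p.$$
Here $|\cdot|_p$ is a smooth family of Euclidean norms, $|\xi|_0=|\xi|$ and $\mathbf b(0)=0$. The $\pi^\pm$ are smooth complementary projections of degree zero, with $\pi^-(p,\xi)=\overline{\pi^+(p,-\xi)}$.

The system is invariant under $V\mapsto V(\lambda t,\lambda x)$. Fix $K=20$.

**Theorem 3.1.** For $n\ge n_0$ there are constants $C_*$ and $\epsilon_0>0$ with the following property. Let $V=\sum V_\lambda$ solve (3.1), with $|D|^2V\in C^1([0,t_*];H^\infty)$. Let $d_\lambda>0$ satisfy
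$$\tfrac14\le d_{2\lambda}/d_\lambda\le4,\qquad\sum d_\lambda\le\epsilon_0,\qquad\lambda^{n/2}\|V_\lambda(0)\|\le d_\lambda.$$
Then for all $\mu\le\lambda$ and $R\ge1$,
$$\lambda^{n/2}\|V_\lambda\|_{L^\infty L^2}\le C_*d_\lambda,\tag{3.2}$$
$$\mu^{\frac{n+1}2}\lambda^{\frac n2}\big\|\mathbf 1_{|x-y|\le R/\mu}\,V_\mu(t,x)\otimes V_\lambda(t,y)\big\|_{L^2_{t,x,y}}\le C_*R^{K-\frac12}d_\mu d_\lambda.\tag{3.3}$$

By the regularity of $V$, the best constants in (3.2) and (3.3) are continuous in $t_*$. They are at most $1$ when $t_*=0$. So it suffices to assume both bounds and improve $C_*$ to $C_*/2$. This occupies §§3–7.

Put
$$c_\nu=C_*\sum_\mu\min(\mu/\nu,\nu/\mu)^{1/8}d_\mu.$$
We choose $\epsilon_0$ last, so that $C_*\sum c_\nu\ll1$. **Implicit constants below do not depend on $C_*$.**

### Control functions

Set $p_\nu=\sum_{\mu<\nu}u_\mu$ and $\kappa_\nu(x)=\nu^n\langle\nu x\rangle^{-3n}$. At each time define
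$$\beta_\nu(x)^2=\nu^n\int\langle\nu(x-y)\rangle^{-2K}|V_\nu(y)|^2dy,$$
$$\gamma_\nu(x)^2=\sum_{\mu\le\nu}\Big(\frac\mu\nu\Big)^{3/2}\beta_\mu(x)^2+\sum_{\mu>\nu}\Big(\frac\nu\mu\Big)^{2K}\mu^n\int\langle\nu(x-y)\rangle^{-2K}|V_\mu(y)|^2dy,$$
$$\Gamma_\lambda^2=\sum_{\nu\le\lambda}\frac{\nu\gamma_\nu^2}{c_\nu},\qquad V^*_\lambda=\sum_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^n\kappa_\mu*|V_\mu|+\sum_{\mu>\lambda}\Big(\frac\mu\lambda\Big)^{n/4}\kappa_\lambda*|V_\mu|.$$
The functions $\beta_\nu,\gamma_\nu,\Gamma_\nu$ are weights of order $K$ at scale $\nu$. If one vanishes identically at some time, so do the terms it controls.

The definitions and (3.2) give
$$\beta_\nu\le\gamma_\nu\lesssim c_\nu,\qquad\gamma_\nu\le\nu^{-1/2}\Gamma_\nu,\qquad\Gamma_1\lesssim1,\qquad\kappa_\lambda*V_\lambda^*\lesssim V_\lambda^*.$$
For $\nu\le\mu$ they give
$$(\nu/\mu)^{3/4}\gamma_\nu\le\gamma_\mu\le(\mu/\nu)^K\gamma_\nu,\qquad\Gamma_\nu\le\Gamma_\mu\le(\mu/\nu)^C\Gamma_\nu.\tag{3.4}$$
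Cauchy–Schwarz gives
$$\sum_{\nu\le\lambda}\nu^{1/2}\gamma_\nu\le\Gamma_\lambda,\qquad V_\nu=O_\nu(\beta_\nu),\qquad\partial_{t,x}p_\nu=O_\nu(\nu\gamma_\nu).\tag{3.5}$$
Use the gradient bound for $u_\lambda$ when $\lambda|x-y|\le1$, and the size bound otherwise. Summing gives
$$|p_\nu(x)-p_\mu(y)|\lesssim(\nu^{-1}+|x-y|)^{1/2}\big(\Gamma_\nu(x)+\Gamma_\mu(y)\big),\qquad\nu\le\mu.\tag{3.6}$$

Next we use (3.3). Let $\nu\le\lambda$ and sum over dyadic $R$. The $\mu$-th term of $\gamma_\nu^2$ contributes to $\nu\lambda^n\|\gamma_\nu V_\lambda\|^2_{L^2_{t,x}}$ at most a constant times
$$\min\big((\mu/\nu)^{1/2},(\nu/\mu)^2\big)\,C_*^2d_\mu^2d_\lambda^2.$$
The sum over $\mu$ is $\lesssim c_\nu^2d_\lambda^2$. Dividing by $c_\nu$ and summing gives $\lambda^{n/2}\|\Gamma_\lambda V_\lambda\|_{L^2_{t,x}}\lesssim d_\lambda$.

In the normalization $\lambda^{n/2}\|\cdot\|$, the $\mu$-th term of $V_\lambda^*$ gains a factor $\min(\mu/\lambda,\lambda/\mu)^{n/4}$. This beats every absolute power. Hence
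$$\lambda^{n/2}\|V^*_\lambda\|_{L^\infty L^2}\lesssim C_*d_\lambda,\qquad\lambda^{n/2}\|\Gamma_\lambda V_\lambda^*\|_{L^2_{t,x}}\lesssim d_\lambda,\tag{3.7}$$
$$\lambda^{n/2}\|\langle\lambda(\cdot-x)\rangle^{-K}V_\lambda^*\|\lesssim\gamma_\lambda(x).\tag{3.8}$$
Using (3.7), with Cauchy–Schwarz for the terms $\nu\le1$, we also get
$$\sum_\nu\nu^{1/2}\bar\nu^C\|\gamma_\nu V^*_{\bar\nu}\|_{L^2_{t,x}}\lesssim d_1.\tag{3.9}$$

## 4. Reduction to a half-wave equation

By scaling we work at frequency $1$. Write $\Gamma=\Gamma_1$, $V^*=V_1^*$ and $d=d_1$.

Let $\varphi_j$ be the symbol of $\sum_{2^{-j}\le\mu\le2^j}P_\mu$, so that $\varphi_{j+1}=1$ on $\operatorname{supp}\varphi_j$. Fix a dyadic $\theta\le2^{-10}$. Implicit constants will not depend on it. Put
$$\varphi=\varphi_6,\qquad Q=1-\varphi_4(D),\qquad\tilde a=a^+\varphi_8,$$
$$A_\nu=\tilde a(p_\nu,D)^{\rm h},\qquad v=(\pi^+\varphi)(p_\theta,D)V.$$
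Since $V$ is real, commuting $P_1$ past $p_\theta$ gives
$$V_1=2\operatorname{Re}P_1v+O(\gamma_1V^*).\tag{4.1}$$

A *$\nu$-symbol* is a smooth $m(p,\eta,\xi)$ supported where $|\eta|\approx\nu$, $|\xi|\approx\bar\nu$ and $\varphi_8(\xi+\eta)=1$, with the following bounds.

* If $\nu\le1$, then $m$ and all its derivatives under $\partial_p,\nu\partial_\eta,\partial_\xi$ are $O(\nu)$.
* If $\nu>1$, then $m$ and all its ordinary derivatives are $O(\nu^3)$.

**Lemma 4.1.** Pointwise,
$$(\partial_t+i\mathcal A(p_\lambda,D))V_\lambda=O(\lambda\gamma_\lambda V_\lambda^*),\tag{4.2}$$
$$(\partial_t+iA_\theta)v=\sum_\nu m_\nu(p_\nu;V_\nu,V)+O(\theta^{-1}\Gamma^2V^*).\tag{4.3}$$
Here $m_\nu$ is a $\nu$-symbol for $\nu<\theta$, and $\theta m_\nu$ is a $\nu$-symbol for $\nu\ge\theta$.

*Proof.* **Telescoping.** Write $\mathcal N(V)=\sum_\mu[\mathcal N(V_{\le\mu})-\mathcal N(V_{<\mu})]$. By the fundamental theorem of calculus, each summand is a finite sum of terms
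$$\mu^r\sigma_0(D)\big[\Psi(p_\mu,Y_\mu)\,\sigma(D/\mu)V_\mu\big],\qquad \sigma\in\{1,\sigma_1,\dots,\sigma_J\}.$$
Here $\Psi$ is smooth, and
$$Y_\mu=\big(V_\mu,\ \sigma_i(D/\mu)V_\mu,\ \sigma_i(D/\mu)V_{<\mu}\big)_{i\ge1}=O_\mu(\gamma_\mu).$$
Setting $Y_\mu=0$ leaves exactly the terms $\sigma_0(D)[F(p_\mu)\sigma_1(D)V_\mu]$ with $J=1$. Now apply $\varphi(D)$.

If $\mu\not\approx1$, only the part of $\Psi$ at frequency $\approx\bar\mu$ contributes. To evaluate that part at $x$, expand $\Psi$ to first order about $(p_\mu(x),0)$. The constant term is annihilated. The Taylor remainder, with its derivatives under $\mu^{-1}\partial_y$, is $O(\gamma_\mu(x)^2\langle\mu(x-y)\rangle^C)$.

* For $\mu\ll1$ the linear term is also annihilated. Integration by parts bounds the remainder by $\mu^{2n}\gamma_\mu^2$. The total contribution is $O(\gamma_1^2V^*)$.
* For $\mu\gg1$ the remainder contributes $O(\mu^C\gamma_1^2\,\kappa_1*|V_\mu|)$, which sums to $O(\gamma_1^2V^*)$. The linear term gives an expression bilinear in $V_\mu$ and the part of $V$ at frequency $\approx\mu$. Its size is $O(\mu^C\gamma_1\,\kappa_1*|V_\mu|)$.
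* For $\mu\approx1$ use $\Psi=\Psi(p_\mu,0)+\Psi_Y(p_\mu,0)Y_\mu+O(\gamma_1^2)$.

With $P_1$ in place of $\varphi(D)$, these bounds and (3.5) give (4.2).

For (4.3), when $\mu\approx1$ expand further:
$$\Psi(p_\mu,0)=\Psi(p_\theta,0)+\Psi_p(p_\theta,0)(p_\mu-p_\theta)+O(\theta^{-1}\Gamma^2).$$

**Commuting.** Apply $(\pi^+\varphi_8)(p_\theta,D)$ to the equation for $\varphi(D)V$. In the principal terms, and in $A_\theta v$, separate $p$ and move all functions of $p_\theta$ to the left, using
$$[\sigma(D),e(p_\theta)]f(x)=-\sum_{\nu<\theta}\int_0^1\!\!\int\check\sigma(y)\,\big(e'(p_\theta)\,y\cdot\nabla u_\nu\big)(x-sy)\,f(x-y)\,dy\,ds.$$
The principal terms cancel because $\pi^+\mathcal A\varphi=\tilde a\pi^+\varphi$. The time derivative of $\pi^+(p_\theta,D)$ gives another sum over $\nu<\theta$, with the factor $\partial_tu_\nu$.

**Freezing.** Every remaining term is a rapidly decaying average of products of translates of three kinds of factors:

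* a multiplier applied to one $V_\nu$, of size $O(\nu\gamma_\nu)$ if $\nu<\theta$ and $O(\bar\nu^3\gamma_\nu)$ otherwise;
* a multiplier applied to one $V_\mu$ with $\mu\approx\bar\nu$;
* smooth functions of $p_\theta$ and of $p_{\mu'}$ with $\mu'\approx\bar\nu$.

Replace the arguments of the last factors by $p_\nu(x)$. By (3.6), this changes them by $O(\min(\nu,\theta)^{-1/2}\bar\nu^C\Gamma(x))$ times a polynomial in the translations. By (3.5) the errors sum to $O(\theta^{-1}\Gamma^2V^*)$.

What remains has the form in (4.3). For the support condition, note that either $\xi+\eta\in\operatorname{supp}\varphi$, or $\nu<\theta$ and $\xi+\eta$ lies within $\theta$ of that set. $\square$

For signs $\varepsilon,\varepsilon'$, define the resonance function
$$\Omega_{\varepsilon\varepsilon'}=a^+(p,\xi+\eta)-a^\varepsilon(p,\eta)-a^{\varepsilon'}(p,\xi)=|\xi+\eta|_p-\varepsilon|\eta|_p-\varepsilon'|\xi|_p.$$
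In high dimensions one can divide by it without a null condition.

**Lemma 4.2.** Let $m$ be a $\nu$-symbol. Define $\psi$ and $b$ in one of two ways.

(I) Let $b$ be $\mathcal A$ cut off to a large annulus $|\xi|\approx\bar\nu$, and put
$$\psi[X,Y]=\sum_{\varepsilon,\varepsilon'}\frac{m[\pi^\varepsilon(p,\eta)X,\pi^{\varepsilon'}(p,\xi)Y]}{i\Omega_{\varepsilon\varepsilon'}}.$$

(II) If $\nu\le1$ and $\varphi_8(\xi)=1$ on $\operatorname{supp}m$, let $b=\tilde a$ and put
$$\psi[X,Y]=\sum_\varepsilon\frac{m[\pi^\varepsilon(p,\eta)X,Y]}{i\Omega_{\varepsilon+}}.$$

Let $S=S_{\nu,\bar\nu}$ and $\rho=\bar\nu^C$. Then $G=\psi(p_\nu;V_\nu,\cdot)$ belongs to $\rho S(\beta_\nu)$, and
$$\partial_tG+i\tilde a(p_\nu,D)G-iGb(p_\nu,D)-m(p_\nu;V_\nu,\cdot)\in\rho\nu S(\gamma_\nu^2).\tag{4.4}$$
In case (I), if $\nu\le1$ and $m[X,\pi^+Y]=0$, one may take $\rho=\nu$.

*Proof.* Heron's formula reads
$$\prod_{\varepsilon,\varepsilon'}\Omega_{\varepsilon\varepsilon'}=-4|\xi\wedge\eta|_p^2.$$
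Use it to write $1/\Omega_{\varepsilon\varepsilon'}$ as the product of the other three factors divided by $-4|\xi\wedge\eta|_p^2$. For $\nu\le1$, the factors $\Omega_{\pm+}$ are symbols of size $\nu$, and the factors $\Omega_{\pm-}$ are symbols of size $1$.

The denominator is a definite quadratic form in $\xi\wedge\eta$, so $p$-derivatives do not worsen its singularity. Thus, after $l$ scaled derivatives in $(\eta,\xi)$ and any number of $p$-derivatives, $\psi$ is
$$O\big(\rho\,|\sin\angle(\xi,\eta)|^{-2-l}\big).$$
This is locally square integrable in $\eta$ when $2(l+2)<n-1$. Cutting out a shrinking cone about $\mathbb R\xi$ shows that these derivatives are also weak derivatives. So $\psi/\rho$ satisfies (2.2), and Lemma 2.2 gives $G\in\rho S(\beta_\nu)$.

In $\partial_tG$, the term containing $\partial_tp_\nu$ lies in $\rho\nu S(\gamma_\nu^2)$. In the other term write
$$\partial_tV_\nu(y)=-i\big(\mathcal A(p_\nu(x),D)V_\nu\big)(y)+f_x(y).$$
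By (4.2) and (3.5), $f_x$ and its scaled $x$-derivatives are $O(\nu\gamma_\nu(x)\langle\nu(x-y)\rangle^CV_\nu^*(y))$. By (3.8) and Lemma 2.2, its contribution lies in $\rho\nu S(\gamma_\nu^2)$.

In $\tilde a(p_\nu,D)G$ and $Gb(p_\nu,D)$, separate $p$ and move its functions to the left. By Lemma 2.1(b) the errors lie in the same class. The remaining symbol is
$$i\tilde a(\xi+\eta)\psi[X,Y]-i\psi[\mathcal A(\eta)X,Y]-i\psi[X,b(\xi)Y]=m[X,Y].\qquad\square$$

For $\nu<\theta$ let $W_\nu=m_\nu(p_\nu;V_\nu,\cdot)$, which lies in $\nu S_{\nu,1}(\beta_\nu)$. For $\nu\le\theta$ put
$$W_{<\nu}=\sum_{\mu<\nu}W_\mu\in\nu S_{\nu,1}(\gamma_\nu),\qquad\mathcal P_\nu=\partial_t+iA_\nu-W_{<\nu}.$$

**Lemma 4.3.** We can write $v=\tilde v+N$ and $\mathcal P_\theta\tilde v=F_0+QF_1$, where
$$\|N\|_{L^\infty L^2}\lesssim\theta^{-1}d,\qquad\|F_1\|_{L^2_{t,x}}\lesssim d,$$
$$\|N\|_{L^2_{t,x}}+\|\Gamma\tilde v\|_{L^2_{t,x}}+\|\Gamma^{-1}F_0\|_{L^2_{t,x}}\lesssim\theta^{-2}d.$$

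*Proof.* Call a term negligible if it obeys the bound for $F_0$. The error in (4.3) is negligible by (3.7). By (3.9), a sum $\sum_\nu f^{(\nu)}$ is negligible if
$$\|\Gamma^{-1}f^{(\nu)}\|\lesssim\theta^{-2}\nu^{1/2}\bar\nu^C\|\gamma_\nu V^*_{\bar\nu}\|.\tag{4.5}$$

For $\nu<\theta$, split the second slot of $m_\nu$ using $1=\pi^+\varphi+(1-\varphi)+\pi^-\varphi$.

* The first part gives $W_\nu v$, up to commuting $\pi^+(p_\nu,D)$ into that slot and changing $p_\nu$ to $p_\theta$. Both errors satisfy (4.5), by Lemma 2.1(b) and (3.6).
* The second part gives $F_1=\sum_{\nu<\theta}W_\nu(1-\varphi(D))V$, which is bounded using (3.9). For constant $p$ its Fourier support avoids $\operatorname{supp}\varphi_4$. Lemma 2.1(b) therefore gives
$$(1-Q)W_\nu(1-\varphi(D))\in\nu^2S_{\nu,1}(\gamma_\nu^2).\tag{4.6}$$
So $(1-Q)F_1$ is negligible.

Apply Lemma 4.2(I) to the third part, and to the whole of $m_\nu$ when $\nu\ge\theta$. This gives $G_\nu\in\rho_\nu S_{\nu,\bar\nu}(\beta_\nu)$, where $\rho_\nu=\nu$ for $\nu<\theta$ and $\rho_\nu=\theta^{-1}\bar\nu^C$ otherwise. In both cases
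$$\rho_\nu\min(\nu,\theta)^{-1/2}\le\theta^{-2}\nu^{1/2}\bar\nu^C.\tag{4.7}$$
Set $N=\sum_\nu G_\nu V$. The bounds for $N$ and $\Gamma\tilde v$ follow from (3.7), (3.9) and $C_*\sum c_\nu\le1$.

Let $\tilde V$ be the sum of the $V_\mu$, $\mu\approx\bar\nu$, on which $G_\nu$ acts. By (4.4), $(\partial_t+iA_\theta)G_\nu\tilde V$ equals the term to be removed, plus an error satisfying (4.5), plus
$$i\big(A_\theta-\tilde a(p_\nu,D)\big)G_\nu\tilde V+G_\nu\big(\partial_t+i\mathcal A(p_\nu,D)\big)\tilde V.$$
Put $w=\min(\nu,\theta)^{-1/2}\bar\nu^C\Gamma$. By (3.6), the kernel of $A_\theta-\tilde a(p_\nu,D)$ is $O(w(x)\kappa_1(x-y))$. By (3.6) and (4.2), $(\partial_t+i\mathcal A(p_\nu,D))\tilde V=O(wV_{\bar\nu}^*)$. So both terms satisfy (4.5), by (4.7) and Lemma 2.1(a).

Finally $W_{<\theta}v=W_{<\theta}\tilde v+W_{<\theta}N$, and $\|\Gamma^{-1}W_{<\theta}N\|\lesssim\|N\|$. $\square$

## 5. Operators that almost commute with the equation

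Let $\mathcal K_0$ be the complexified target of $V$, and let $\mathcal I$ be a finite set. Put $\mathcal K=\mathcal K_0\oplus\mathcal K_0^{\mathcal I}$. Extend $W_\nu$ by zero to the second summand, where $\mathcal P_\nu$ then acts as $\partial_t+iA_\nu$.

Call a symbol $\chi(\xi)\in\operatorname{End}\mathcal K$ *admissible* if $\|\partial^\alpha\chi\|\lesssim\theta^{-|\alpha|}$ for all $\alpha$.

**Proposition 5.1.** There is $\delta_0>0$ such that for each $0<\delta\le\delta_0$ there is an invertible operator $\mathcal U(t)$ with the following properties. It is block diagonal, and scalar on the second summand. For admissible $\chi$, the operator $\Phi(\chi)=\mathcal U^{-1}\chi(D)\mathcal U$ satisfies
$$\Phi(\chi)-\chi(D)\in\delta S_{\theta,\theta}(1).\tag{5.1}$$
If also $\chi=\chi\varphi_2$, then
$$\|\Gamma_\theta^{-1}\Phi(\chi)Q\|\lesssim\theta^{-3/2},\qquad\|\Gamma_\theta^{-1}[\mathcal P_\theta,\Phi(\chi)]\Gamma_\theta^{-1}\|\lesssim\theta^{-2}\delta^{-1}.\tag{5.2}$$
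The constants are independent of $\theta$, $\delta$ and $\mathcal I$.

*Proof.* **Step 1: the generators.** Fix $\nu<\theta$, and write $S=S_{\nu,1}$. Let
$$\mathfrak g(w)=\nu^{-1}\{\text{scalar elements of }S(w)\}+S(w).$$
By Lemma 2.1,
$$[\mathfrak g(w),\mathfrak g(w')]\subset\mathfrak g(ww'),\qquad[\mathfrak g(w),S_{\nu,\theta}(1)]\subset\theta^{-1}S_{\nu,\theta}(w).\tag{5.3}$$

Put $X_\nu=u_\nu\cdot\partial_p\tilde a(p_\nu,D)$. By Taylor's formula,
$$H_\nu:=\mathcal P_{2\nu}-\mathcal P_\nu\in iX_\nu^{\rm h}-W_\nu+\nu\mathfrak g(\gamma_\nu^2)\subset\nu\mathfrak g(\gamma_\nu).$$
Let $\mathcal D=[\partial_t+iA_\nu,\cdot]$, and note that $A_\nu-\tilde a(p_\nu,D)\in\nu S(\gamma_\nu)$. Lemma 4.2(II) gives $G^0,G^1\in S(\beta_\nu)$, with $G^1$ scalar, such that
$$\mathcal DG^0=W_\nu\varphi(D),\qquad\mathcal DG^1=\nu X_\nu\varphi(D)\qquad\text{modulo }\nu S(\gamma_\nu^2).\tag{5.4}$$

We switch these corrections off where the wave is large. Put
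$$\tau=\theta\delta c_\nu,\qquad\zeta=(1+\beta_\nu^2/\tau^2)^{-1}.$$
By (4.2) and (3.8), $\partial_t(\beta_\nu^2)=O_\nu(\nu\beta_\nu\gamma_\nu)$. Therefore
$$\zeta\beta_\nu=O_\nu(\tau),\qquad1-\zeta=O_\nu(\gamma_\nu/\tau),\qquad\partial_{t,x}\zeta=O_\nu(\nu\gamma_\nu/\tau).$$
In particular $\mathcal D\zeta\in\nu\tau^{-1}S(\gamma_\nu)$. So (5.4) holds for $\zeta G^0$ and $\zeta G^1$ modulo $\nu\tau^{-1}S(\gamma_\nu^2)$.

Define
$$Z_\nu=i\nu^{-1}(\zeta G^1)^{\rm h}-\zeta G^0\in\mathfrak g(\gamma_\nu)\cap\tau\mathfrak g(1),$$
$$B_\nu=i\big(X_\nu(1-\varphi(D))\big)^{\rm h}-W_\nu(1-\varphi(D))\in S(\gamma_\nu).$$
As in (4.6), $B_\nu-QB_\nu Q\in\nu S(\gamma_\nu^2)$. Also $[W_{<\nu},Z_\nu]\in\nu S(\gamma_\nu^2)$. Hence
$$[\mathcal P_\nu,Z_\nu]=H_\nu-QB_\nu Q+E_\nu,\qquad E_\nu\in\nu\tau^{-1}\mathfrak g(\gamma_\nu^2).\tag{5.5}$$

Let $w$ be a weight at scale $\nu$. By Lemma 2.1(b), $wZ_\nu w^{-1}$ is skew-adjoint up to an operator of norm $O(\tau)$. Thus
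$$\|we^{sZ_\nu}w^{-1}\|\le e^{O(c_\nu)},\qquad|s|\le1.\tag{5.6}$$

Set
$$\mathcal U=\cdots e^{Z_{\theta/4}}e^{Z_{\theta/2}}.$$
The regularity of $V$ gives $\|Z_\nu\|\lesssim_V\nu^{n/2-3}$. By (5.5), $\sum\|\partial_tZ_\nu\|$ is finite too. So the product converges in operator norm, together with its time derivative.

We may therefore start the product at a tiny frequency $\nu_*$, prove uniform bounds, and let $\nu_*\to0$. The initial commutator $[\mathcal P_{\nu_*},\chi(D)]$ tends to zero in norm.

Put $M_{\nu_*}=\chi(D)$. For $0\le s\le1$ put $M_\nu(s)=e^{-sZ_\nu}M_\nu e^{sZ_\nu}$, and let $M_{2\nu}=M_\nu(1)$.

**Step 2: no derivative is lost.** Use the norms of $S_{\nu,\theta}$. Since $M'=[M,Z_\nu]$,
$$\frac d{ds}\mathrm{ad}^\alpha M=[\mathrm{ad}^\alpha M,Z_\nu]+\sum_{\alpha'<\alpha}\binom\alpha{\alpha'}[\mathrm{ad}^{\alpha'}M,\mathrm{ad}^{\alpha-\alpha'}Z_\nu].$$
In the sum $|\alpha'|+1\le|\alpha|\le k$. So Lemma 2.1(c) bounds each of its terms by a constant times
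$$\frac\nu\theta\cdot\frac\tau\nu\,\|M\|_k=\delta c_\nu\|M\|_k.$$
This uses two extra derivatives of $Z_\nu$, but none of $M$. Duhamel's formula, (5.6) and Gronwall's inequality give
$$\|M_\nu(s)\|_k\le e^{O(c_\nu)}\|M_\nu\|_k.$$
The norms decrease as $\nu$ increases, and $\sum c_\nu\le1$. Therefore $M_\nu(s)\in S_{\nu,\theta}(1)$ uniformly. Now (5.3) gives
$$M_\nu(s)-M_\nu\in\delta c_\nu S_{\nu,\theta}(1)\cap\theta^{-1}S_{\nu,\theta}(\gamma_\nu).\tag{5.7}$$
Summing proves (5.1), and the same bound at every intermediate stage.

**Step 3: frequency tails.** From now on $\chi=\chi\varphi_2$. Write $M=M_\nu(s)$, and let $\hat M$ be the corresponding operator for the symbol $\varphi_2$. Put $Q_1=1-\varphi_3(D)$. Since $M=M\hat M$ and $Q=QQ_1$,
$$MQ\,(1-\hat MQ_1)=M[\hat M,Q]Q_1.$$
Because $\varphi_2(D)Q_1=0$, we have $\|\hat MQ_1\|\lesssim\delta$. This is at most $1/2$ if $\delta_0$ is small.

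By (5.7), Lemma 2.1(c) and (3.4),
$$[\hat M,Q]\in\sum_{\mu\le\nu}\mu\theta^{-2}S_{\mu,\theta}(\gamma_\mu)\subset\nu\theta^{-2}S_{\nu,\theta}(\gamma_\nu).$$
Invert $1-\hat MQ_1$, and repeat the argument with the factors in reverse order. This gives
$$\|\gamma_\nu^{-1}MQ\|+\|QM\gamma_\nu^{-1}\|\lesssim\nu\theta^{-2}.\tag{5.8}$$
At the last stage this implies the first bound in (5.2).

**Step 4: the commutator.** Put $\mathcal C(s)=[\mathcal P_\nu+sH_\nu,M_\nu(s)]$. By the Jacobi identity and (5.5), the terms $[H_\nu,M]$ cancel:
$$\mathcal C'=[\mathcal C,Z_\nu]+\mathcal E_\nu,\qquad\mathcal E_\nu=\big[M,\ E_\nu+s[H_\nu,Z_\nu]-QB_\nu Q\big].$$
By (5.3) and (5.8),
$$\|\gamma_\nu^{-1}\mathcal E_\nu\gamma_\nu^{-1}\|\lesssim\theta^{-2}\delta^{-1}\nu/c_\nu.$$
By (5.6), this bound survives conjugation by all later factors $e^{sZ_\mu}$, $\mu\ge\nu$. Duhamel's formula and Cauchy–Schwarz give
$$|\langle[\mathcal P_\theta,\Phi(\chi)]f,g\rangle|\lesssim\theta^{-2}\delta^{-1}\sum_{\nu<\theta}\frac\nu{c_\nu}\|\gamma_\nu f\|\|\gamma_\nu g\|\le\theta^{-2}\delta^{-1}\|\Gamma_\theta f\|\|\Gamma_\theta g\|.\qquad\square$$

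## 6. The energy estimate

Let $\chi=(\chi_\omega)_{\omega\in\mathcal I}$ be an admissible column of scalar symbols with $\chi=\chi\varphi_2$. Regard it as a map from the first summand of $\mathcal K$ to the second. Put
$$T=\Phi(\chi),\qquad z=(z_\omega)=T\tilde v.$$
By Lemma 4.3 and (5.1),
$$(\partial_t+iA_\theta)z=f:=[\mathcal P_\theta,T]\tilde v+TQF_1+TF_0,\qquad\|\Gamma_\theta z\|_{L^2_{t,x}}\lesssim\theta^{-2}d.\tag{6.1}$$

**Lemma 6.1.** Let $\Theta$ multiply each component $z_\omega$ by a function $\Theta_\omega(t,x)$ with $|\Theta_\omega|\le1$. Then
$$\int|\langle f,\Theta z\rangle|\,dt\lesssim\delta^{-1}\theta^{-K-5}d^2.\tag{6.2}$$

*Proof.* By (5.2), the first two terms of $f$ contribute $\lesssim\delta^{-1}\theta^{-6}d^2$. The third contributes at most
$$\|\Gamma^{-1}F_0\|_{L^2_{t,x}}\,\|\Gamma\,T^*\Theta T\tilde v\|_{L^2_{t,x}}.$$
Since $\Theta$ commutes with $x$, we have $\|\mathrm{ad}_x^\alpha(T^*\Theta T)\|\lesssim\theta^{-|\alpha|}$. The weight $\Gamma$ has order $K$ at scale $1$. By Lemma 2.1(a), moving it through $T^*\Theta T$ costs $\theta^{-K-1}$. Lemma 4.3 finishes the proof. $\square$

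It will matter in §7 that $\theta^{-K}$ is lost only once in this quadratic estimate.

Now take $\theta=2^{-10}$, one symbol $\chi=\varphi_1$, and $\Theta=1$. Since $A_\theta$ is self-adjoint and $\|z(0)\|\lesssim d$, we get $\|z\|_{L^\infty L^2}\lesssim\delta^{-1/2}d$. Also
$$\varphi_1(D)v=z+TN+(\varphi_1(D)-T)v.$$
Let $C_0\le C_*$ be the best constant in (3.2). By (4.1), (5.1) and $C_*c_1\le1$,
$$\|V_1\|_{L^\infty L^2}\lesssim(\delta^{-1/2}+\delta C_0)d.$$
By scaling the same holds at every frequency, so $C_0\lesssim\delta^{-1/2}+\delta C_0$. Choosing $\delta$ small gives $C_0\lesssim1$. This improves (3.2) when $C_*$ is large.

For general $\theta$, $\delta$ and $\chi$ we now have
$$\|v\|_{L^\infty L^2}\lesssim d,\qquad\|z\|_{L^\infty L^2}\lesssim\theta^{-1}d.\tag{6.3}$$

## 7. The interaction estimate

It remains to improve (3.3). Rescale to $\mu=1\le\lambda$, and fix $R\ge1$. For a large constant $L$ to be chosen, take
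$$\theta\approx(LR)^{-1},\qquad\delta=L^{-n}\theta.$$
Implicit constants do not depend on $L$.

Let $\mathcal I$ be a maximal $\theta$-separated subset of $\mathbb S^{n-1}$. Choose real symbols $\chi_\omega$ supported in
$$\{1/4\le|\xi|\le4,\ |\xi/|\xi|-\omega|\le2\theta\},$$
with $\sum\chi_\omega^2=1$ on $\operatorname{supp}P_1$. By bounded overlap, they can be chosen to form an admissible column.

Let $v',N',\chi',T',z'$ be the corresponding objects at frequency $\lambda$, obtained by rescaling. Their bounds hold with $d'=\lambda^{-n/2}d_\lambda$ in place of $d$, and with $\Gamma_{\theta\lambda}$ in place of $\Gamma_\theta$. The unweighted $L^2_{t,x}$ bounds for $N'$ and for the error in (4.1) gain a factor $\lambda^{-1/2}\le1$.

Call $\omega,\omega'$ *separated* if $|\omega-\omega'|\ge C_1\theta$. The constant $C_1$ is fixed below, independently of $L$.

### 7.1. The Morawetz weight

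For $x=(x_1,x_\perp)$, define $\Theta(x)\in(-\pi/2,\pi/2)$ by
$$x_1=\tan\Theta+\Theta\,\langle x_\perp\rangle.$$
Then
$$\varrho:=\partial_1\Theta=(\sec^2\Theta+\langle x_\perp\rangle)^{-1},\qquad\nabla_\perp\Theta=-\varrho\,\Theta\,\nabla\langle x_\perp\rangle.$$
So $|\nabla\Theta|\le2\varrho$, and $\tan\Theta$ is Lipschitz. It follows that
$$\langle x\rangle^{-2}\lesssim\varrho\lesssim\langle x\rangle^{-1},\qquad\varrho(x)\lesssim\langle x-y\rangle^2\varrho(y),\qquad|\nabla^2\Theta|\lesssim\varrho.$$

For a separated pair, let $O$ be a rotation taking $\omega-\omega'$ to the positive $x_1$-axis. Put
$$\Theta_{\omega\omega'}(x)=\Theta(\theta Ox),\qquad\varrho_{\omega\omega'}(x)=\theta\varrho(\theta Ox).$$
Define
$$I(t)=\sum_{\rm sep}\iint\Theta_{\omega\omega'}(x-y)\,|z_\omega(x)|^2|z'_{\omega'}(y)|^2\,dx\,dy.$$
By (6.3), $|I|\lesssim\theta^{-4}(dd')^2$.

### 7.2. Separated directions

Fix $y$, and abbreviate $\Theta_{\omega\omega'}(\cdot-y)$ and $\varrho_{\omega\omega'}(\cdot-y)$ to $\Theta$ and $\varrho$. We claim that
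$$\langle i[A_\theta,\Theta]z_\omega,z_\omega\rangle=\int\big(\nabla\Theta\cdot\nabla_\xi a^+(p_\theta,\omega)+O(\theta\varrho)\big)|z_\omega|^2dx.\tag{7.1}$$

To see this, expand $\Theta$ by Taylor's formula in the kernel of the commutator. Up to the stated error, the left side becomes
$$\operatorname{Re}\langle\nabla\Theta\cdot(\nabla_\xi\tilde a)(p_\theta,D)z_\omega,z_\omega\rangle.$$
Let $\tilde\chi_\omega$ be a slightly wider cutoff that equals $1$ on $\operatorname{supp}\chi_\omega$. Since $\Phi$ is multiplicative, $z_\omega=\Phi(\tilde\chi_\omega)z_\omega$ exactly. By (5.1),
$$\big((\nabla_\xi\tilde a)(p_\theta,D)-\nabla_\xi a^+(p_\theta,\omega)\big)\Phi(\tilde\chi_\omega)\in(\theta+\delta)S_{\theta,\theta}(1).$$
By Lemma 2.1(a), this operator has norm $O(\theta)$ on $L^2(\varrho\,dx)$. This proves (7.1). The same proof applies to $z'$.

Thus, apart from forcing terms, the integrand of $I'(t)$ is $|z_\omega(x)|^2|z'_{\omega'}(y)|^2$ times
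$$\nabla\Theta_{\omega\omega'}(x-y)\cdot\big(\nabla_\xi a^+(p_\theta(x),\omega)-\nabla_\xi a^+(p_{\theta\lambda}(y),\omega')\big)+O(\theta\varrho_{\omega\omega'}).\tag{7.2}$$
We have
$$\nabla_\xi a^+(p,\omega)-\nabla_\xi a^+(p,\omega')=\omega-\omega'+O(|p|\,|\omega-\omega'|),$$
and $|p|$ is small. Put $\Delta=|p_\theta(x)-p_{\theta\lambda}(y)|$. If $C_1$ is large, (7.2) is at least
$$\varrho_{\omega\omega'}\big(2\theta-O(\Delta)\big)\ge\theta\varrho_{\omega\omega'}-O(\theta^{-1}\varrho_{\omega\omega'}\Delta^2).$$
Since $\varrho_{\omega\omega'}\lesssim(\theta^{-1}+|x-y|)^{-1}$, estimate (3.6) gives
$$\varrho_{\omega\omega'}\Delta^2\lesssim\Gamma_\theta(x)^2+\Gamma_{\theta\lambda}(y)^2.$$
By (6.1) and (6.3), the total contribution of the $\Delta^2$ term is $\lesssim\theta^{-7}(dd')^2$.

The forcing term from $z$ has the form in Lemma 6.1, with multipliers
$$\Theta_\omega(t,x)=\sum_{\omega'}\int\Theta_{\omega\omega'}(x-y)|z'_{\omega'}(y)|^2dy=O(\theta^{-2}d'^2).$$
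It contributes $\lesssim\delta^{-1}\theta^{-K-7}(dd')^2$, and so does the forcing term from $z'$.

Integrate $I'$ in time and use $\varrho_{\omega\omega'}\gtrsim\theta\langle\theta(x-y)\rangle^{-2}$. With the notation
$$\|F\|_*=\|\langle\theta(x-y)\rangle^{-K}F\|_{L^2_{t,x,y}},$$
we obtain
$$\sum_{\rm sep}\|z_\omega\otimes z'_{\omega'}\|_*^2\lesssim L^n\theta^{-K-10}(dd')^2.\tag{7.3}$$

### 7.3. Nearly parallel directions

Summing (3.3) over dyadic radii $\ge1/\theta$ gives
$$\|v\otimes v'\|_*\lesssim C_*\theta^{-K+1/2}dd'.\tag{7.4}$$
Decompose the two-particle multiplier as
$$P_1\otimes P_\lambda=\Pi+\sum_{\rm sep}P_1\chi_\omega^2\otimes P_\lambda\chi'^2_{\omega'}.\tag{7.5}$$
The symbol $\Pi(\xi,\xi')$ is supported where $|\xi|\le2$ and $\angle(\xi,\xi')\lesssim\theta$. Its derivatives of order $l$ are $O(\theta^{-l})$.

Use the coordinates $(x-y,y)$, whose dual variables are $(\xi,\xi+\xi')$. For fixed $\xi+\xi'$, the frequency $\xi$ lies within $O(\theta)$ of a line. Apply Plancherel in $y$, and Bernstein's inequality in the $n-1$ components of $x-y$ transverse to that line. This gives
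$$\|\mathbf 1_{|x-y|\le R}\,\Pi\|\lesssim(R\theta)^{(n-1)/2}.$$
Since $K$ is even, $\langle\theta(x-y)\rangle^K$ is a polynomial. Commuting it through $\Pi$ produces symbols with the same support and bounds, multiplied by polynomials that are bounded on $|x-y|\le R$. Therefore
$$\|\mathbf 1_{|x-y|\le R}\,\Pi(v\otimes v')\|_{L^2_{t,x,y}}\lesssim L^{-(n-1)/2}\|v\otimes v'\|_*.\tag{7.6}$$

### 7.4. Closing the bootstrap

By Lemma 2.1(a), the rows $(P_1\chi_\omega)_\omega$ and $(P_\lambda\chi'_{\omega'})_{\omega'}$ are bounded for the norm $\|\cdot\|_*$. So the separated part of (7.5), applied to $v\otimes v'$, is bounded by
$$\Big(\sum_{\rm sep}\|\chi_\omega(D)v\otimes\chi'_{\omega'}(D)v'\|_*^2\Big)^{1/2}.$$
Replacing $\chi(D)v\otimes\chi'(D)v'$ by $Tv\otimes T'v'$ costs $O(\delta\|v\otimes v'\|_*)$, by (5.1). Replacing $Tv\otimes T'v'$ by $z\otimes z'$ costs $O(\theta^{-3}dd')$, by Lemma 4.3 and (6.3).

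By (4.1) and (3.7), passing from $P_1v\otimes P_\lambda v'$ to $V_1\otimes V_\lambda$ costs a constant factor and an error $O(dd')$. Combining this with (7.3), (7.4) and (7.6),
$$\frac{\|\mathbf 1_{|x-y|\le R}V_1\otimes V_\lambda\|_{L^2_{t,x,y}}}{dd'}\lesssim L^{-\frac{n-1}2}C_*(LR)^{K-\frac12}+L^{\frac n2}(LR)^{\frac K2+5}.$$
Since $K=20$, we have $K/2+5\le K-1/2$. Since $n>2K$, we can fix $L$ so that the first term contributes at most $\frac14C_*R^{K-1/2}$. We then choose $C_*$ so large that the second term does too.

This improves (3.3) and proves Theorem 3.1. $\square$

## 8. Proofs of the main theorems

### Proof of Theorem 1

A linear change of variables that preserves the time slices makes $g(0)$ the Minkowski metric. For an $H^\infty$ solution put $V=(u,|D|^{-1}\partial_tu)$. It solves a system of the form (3.1), with
$$\mathbf b^j=-g^{0j},\qquad|\xi|_p^2=(g^{0j}\xi_j)^2+g^{ij}\xi_i\xi_j.$$
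Apply Theorem 3.1 with
$$d_\lambda=\sum_\mu\min(\mu/\lambda,\lambda/\mu)^2\mu^{n/2}\|V_\mu(0)\|.$$
This gives the bounds in $\mathcal B^{n/2}$ and $\dot{\mathcal H}^s$. It also gives $\|\partial u\|_{L^\infty}\lesssim\sum\lambda d_\lambda<\infty$. So the solution is global forward in time. Time reversal handles $t<0$.

For differences, join two smooth data by a segment. Let $w$ be the derivative of the solution along the segment. It solves
$$g^{\alpha\beta}(u)\partial_\alpha\partial_\beta w=-(dg^{\alpha\beta}(u)w)\,\partial_\alpha\partial_\beta u+(dq(u)w)(\partial u,\partial u)+q(u)(\partial w,\partial u)+q(u)(\partial u,\partial w).$$
No $\partial_t^2u$ occurs on the right, because $g^{00}$ is constant. For every constant $c>0$, the vector
$$V=\big(u,\ |D|^{-1}\partial_tu,\ c|D|^{-1}w,\ c|D|^{-2}\partial_tw\big)$$
therefore solves one fixed system of the form (3.1). The last equation has $r=3$, and the eigenvalues $a^\pm$ are unchanged.

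Choose $c$ so that $c\|w[0]\|_{\mathcal B^{n/2-1}}=\epsilon$. Theorem 3.1 gives $\|w[t]\|_{\mathcal B^{n/2-1}}\lesssim\|w[0]\|_{\mathcal B^{n/2-1}}$. Integrating along the segment gives the difference bound.

Now let smooth data converge in $\mathcal X$. Their envelopes $d_\lambda$ converge in $\ell^1$, so by (3.2) the high-frequency tails of the solutions are uniformly small. The difference bound controls the remaining frequencies. Hence the solutions converge in $C_b(\mathbb R;\mathcal X)$. The same argument proves continuity, also in $\mathcal X\cap\dot{\mathcal H}^s$.

Finally, $u$ converges uniformly and $\partial u$ converges in $L^\infty_tL^n_x$. So the limit solves (1.1), written in divergence form. $\square$

### Proof of Theorem 2

By [HKM] we may assume $s<n/2+2$. Let $s_1=\min(s,(n+1)/2)$. After a rescaling that depends only on the size of the data, $u[0]=(u_0,u_1)$ is as small as we wish in $\dot{\mathcal H}^{s_1}$.

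Take $\chi\in C_c^\infty$ equal to $1$ on a ball that is large compared with $n$ and the propagation speed. For $j\in\mathbb Z^n$ put
$$f^j=\chi(\cdot-j)\,(u_0-u_0(j),\ u_1).$$
Split the data at frequency $1$ and use $n/2<s_1<n/2+1$. This gives
$$\|f^j\|_{\mathcal H^{s_1}}\lesssim\|u[0]\|_{\dot{\mathcal H}^{s_1}},\qquad\sum_j\big(\|f^j\|^2_{\mathcal H^s}+|u_0(j)|^2\big)\lesssim\|u[0]\|^2_{\mathcal H^s}.$$

Apply Theorem 1 to the equation for $u-u_0(j)$ with data $f^j$. Its constants are uniform in $j$, because the values $u_0(j)$ lie in a compact set. The solutions $w^j$ have supports of bounded diameter for $|t|\le1$. Hence $\|w^j[t]\|_{\mathcal H^s}\lesssim\|f^j\|_{\mathcal H^s}$ there.

By finite speed of propagation, the functions $u_0(j)+w^j$ agree on the overlaps of the sets $\{|t|\le1,\ |x-j|\le n\}$. This holds first for smooth data, and then for limits. They patch to a solution in $C([-1,1];\mathcal H^s)$. For $H^\infty$ data, $\partial u$ is bounded, so this is the classical solution.

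For nearby data keep the same constants $u_0(j)$. Each $w^j$ depends continuously on the data by Theorem 1. Along a convergent sequence of data, the tails in $j$ are uniformly small by the square-sum bound. This proves continuity.

**Sharpness.** Consider Nirenberg's example
$$u_{tt}-\Delta u=u_t^2-|\nabla u|^2,\qquad u[0]=(0,u_1).$$
While $u$ is smooth, $\phi=1-e^{-u}$ is a free wave, and $\phi<1$. For $t_0>0$,
$$\phi(t_0,0)=(2\pi)^{-n}\int|\xi|^{-1}\sin(t_0|\xi|)\,\hat u_1(\xi)\,d\xi.$$
This functional is unbounded on $H^{n/2-1}$, because $|\xi|^{-1}\langle\xi\rangle^{1-n/2}\sin(t_0|\xi|)\notin L^2$. So there are Schwartz data, arbitrarily small in $\mathcal H^{n/2}$, for which the free wave exceeds $1$ at $(t_0,0)$. The corresponding solutions blow up by time $t_0$. Since $t_0$ is arbitrary, the statement fails for every $s\le n/2$. $\square$

## References

[AIT] A. Ai, M. Ifrim, D. Tataru, *The time-like minimal surface equation in Minkowski space: low regularity solutions*, arXiv:2110.15296.

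[B] R. Beals, *Characterization of pseudodifferential operators and applications*, Duke Math. J. 44 (1977).

[BC] H. Bahouri, J.-Y. Chemin, *Équations d'ondes quasilinéaires et estimations de Strichartz*, Amer. J. Math. 121 (1999).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

[CW] C. Wang, *Sharp local well-posedness for quasilinear wave equations with spherical symmetry*, J. Eur. Math. Soc. 25 (2023).

[HKM] T. Hughes, T. Kato, J. Marsden, *Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity*, Arch. Rational Mech. Anal. 63 (1977).

[IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

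[IT] M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, arXiv:2404.09970.

[K] S. Klainerman, *A commuting vectorfields approach to Strichartz-type inequalities and applications to quasi-linear wave equations*, Int. Math. Res. Not. (2001).

[KR] S. Klainerman, I. Rodnianski, *Improved local well-posedness for quasilinear wave equations in dimension three*, Duke Math. J. 117 (2003).

[KRS] S. Klainerman, I. Rodnianski, J. Szeftel, *The bounded $L^2$ curvature conjecture*, Invent. Math. 202 (2015).

[L] H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).

[MR] G. Moschidis, I. Rodnianski, *On well-posedness for the timelike minimal surface equation*, arXiv:2504.01244.

[NP] F. Nazarov, V. Peller, *Functions of perturbed $n$-tuples of commuting self-adjoint operators*, arXiv:1308.5147; J. Funct. Anal. 266 (2014).

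[Sh] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[ST] H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).

[St] J. Sterbenz, *Global regularity for general non-linear wave equations I. (6+1) and higher dimensions*, arXiv:math/0402193.

[T1] D. Tataru, *Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation*, Amer. J. Math. 122 (2000).

[T2] D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002).

[T3] D. Tataru, *Nonlinear wave equations*, Proc. ICM 2002, arXiv:math/0304397.

[T4] D. Tataru, *On the equation $\Box u=|\nabla u|^2$ in 5+1 dimensions*, Math. Res. Lett. 6 (1999).

[Tao] T. Tao, *Global regularity of wave maps I*, Int. Math. Res. Not. (2001).

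[W1] Q. Wang, *Rough solutions of Einstein vacuum equations in CMCSH gauge*, arXiv, January 2012; Comm. Math. Phys. 328 (2014).

[W2] Q. Wang, *A geometric approach for sharp local well-posedness of quasilinear wave equations*, Ann. PDE 3 (2017).
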